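\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times,paralist}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=red]{hyperref}
\usepackage{framed}

\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{reminder}[1]{\smallskip\noindent{\bf Reminder of #1. }\em}{\smallskip}

\newcommand{\ov}{\text{\bf OV}}
\newcommand{\AC}{{\sf AC}}
\newcommand{\AND}{{\sf AND}}
\newcommand{\OR}{{\sf OR}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Epl}{\E_{\rm pl}}
\newcommand{\Enull}{\E_{\rm null}}
\newcommand{\Dep}{\operatorname{Dep}}
\newcommand{\enc}{\operatorname{enc}}

\begin{document}

\title{Orthogonal Vectors: Super-Quadratic Formula Lower Bounds\\ and the Conjecture for Constant-Depth Circuits}
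\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\sc $k$-Orthogonal Vectors} problem ($k$-\ov{}) asks whether $k$ lists of $n$ Boolean vectors contain $k$ vectors, one per list, whose coordinatewise product is zero. It is conjectured to need $n^{k-o(1)}$ time once the dimension is $\omega(\log n)$. Kane and Williams proved nearly quadratic lower bounds for formulas and branching programs, which are essentially optimal when $k=2$.

We prove two further lower bounds. Both hold for every $\eps>0$, in dimension $O_{k,\eps}(\log n)$.
\begin{compactitem}
\item For every $k\geq 3$, DeMorgan formulas for $k$-\ov{} have size at least $n^{3-3/(2k-2)-\eps}$. In particular, 3-\ov{} needs size $n^{9/4-\eps}$. The previous bounds were quadratic, up to a logarithmic factor, for every $k$.
\item For every $k \geq 2$, circuits of any constant depth for $k$-\ov{} have at least $n^{k-\eps}$ wires. So the conjecture is true for $\AC^0$ circuits with size measured in wires, which answers a question of Paturi. This was known only in polylogarithmic dimension or higher, or for $k=2$ at depth three.
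\end{compactitem}

Both proofs hide an orthogonal tuple in a random instance, and count the gates at which information about different members of the tuple is brought together. The method is also tight on random inputs:
\begin{compactitem}
\item If each input bit is $1$ with probability $p$, then in the hardest dimension, $\AC^0$ circuits that solve 2-\ov{} with error $o(1)$ need $n^{2-O(p)}$ wires. This matches the $n^{2-\Omega(p)}$ construction of Kane and Williams.
\end{compactitem}
\end{abstract}

\thispagestyle{empty}
\newpage
\setcounter{page}{1}
\setlength{\parskip}{0.7ex plus 0.2ex minus 0.2ex}
\setlength{\parindent}{10pt}

\section{Introduction}

This paper concerns the following problem, for a constant $k\geq 2$.

\begin{framed}
\noindent{\sc $k$-Orthogonal Vectors} ($k$-\ov{})\\
Given: $k$ lists, each holding $n$ vectors from $\{0,1\}^d$\\
Decide: Can we pick $v_1,\ldots,v_k$, one from each list, with $v_1[j]\cdots v_k[j]=0$ for all $j\in[d]$?
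\end{framed}

We call such a tuple \emph{orthogonal}, and we write \ov{} for 2-\ov{}. Checking all tuples takes $O(n^kd)$ steps, and can be done by a depth-three formula of that size. For $d=c\log n$, the fastest known algorithms for \ov{} take $n^{2-1/O(\log c)}$ time~\cite{AWY15,CW16}. The saving fades as $c$ grows, and this is believed to be unavoidable.

\begin{conjecture}[$k$-OV Conjecture~\cite{Wil05,VW18}]
For all $k\geq2$ and $\eps>0$, there is a constant $c$ such that no $O(n^{k-\eps})$-time algorithm solves $k$-\ov{} in dimension $c\log n$.
\end{conjecture}

The conjecture yields tight lower bounds for Edit Distance~\cite{BI15} and many other problems~\cite{VW18}. Its traditional support was the Strong Exponential Time Hypothesis~\cite{Wil05}. Refutations of that hypothesis were announced in October 2026, and they are not known to affect $k$-\ov{} (see the account in~\cite{Chu26}). This adds to the interest of unconditional evidence.

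Kane and Williams~\cite{KW19} proved the case $k=2$ in several restricted models. Once $d\geq2\log n$, their bounds are $\Omega(n^2/\log d)$ for formulas with bounded fan-in or with symmetric gates, and $\Omega(n^2/(\log d\,\log(nd)))$ for branching programs. Choudhury, Limaye, Sreenivasaiah and Srinivasan~\cite{CLSS26} sharpened these to $\Omega(n^2d)$ for binary formulas and $\Omega(n^2d/\log(nd))$ for branching programs, and also proved the case $k=2$ for monotone circuits. Their formula bound matches exhaustive search, so for formulas nothing more can be gained at $k=2$.

The paper~\cite{KW19} points to two ways forward. One is to get past $n^2$ for 3-\ov{}. The other, a question it attributes to Paturi, is to prove the conjecture for $\AC^0$ \emph{circuits}, which may reuse intermediate results. We do the first for DeMorgan formulas, and the second with size measured in wires.

\subsection{Stronger Lower Bounds in Restricted Models}

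A \emph{DeMorgan formula} is a binary tree of \AND{} and \OR{} gates with literals at the leaves. Its size is the number of leaves.

\begin{theorem}[Super-Quadratic Formula Lower Bounds]\label{thm:formula}
For every $k\geq3$ and $\eps>0$ there is a constant $c$ such that, for all large $n$ and all $d\geq c\log n$, every DeMorgan formula for $k$-\ov{} has size at least
\[n^{3-\frac{3}{2(k-1)}-\eps}.\]
\end{theorem}

This is $n^{9/4-\eps}$ for 3-\ov{} and $n^{5/2-\eps}$ for 4-\ov{}. To our knowledge, the best previous bound in logarithmic dimension, for any fixed $k$, was the $\Omega(n^2\log n)$ inherited from \ov{}. The proofs in~\cite{KW19,CLSS26} use Nechiporuk's method~\cite{Nec66}, which cannot exceed the square of the input length. As $k$ grows our exponent approaches $3$, the largest exponent known for any explicit function~\cite{Has98,Tal14}. The theorem is specific to the DeMorgan basis, and it does not reach the conjectured $n^{3-\eps}$ for 3-\ov{}.

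\paragraph{Circuits of small depth.} Our circuits have \AND{} and \OR{} gates of unbounded fan-in and fan-out, and take literals as inputs. (Internal negations can be removed by doubling the circuit.)

\begin{theorem}[The $k$-OV Conjecture for $\AC^0$ Circuits]\label{thm:ac0}
For every $k\geq2$ there is a constant $C_k$ such that the following holds for all large $n$. Let $d=c\log n$ with $c\geq20^k$. Then every depth-$h$ circuit for $k$-\ov{} has at least
\[\frac{n^{k-10k/c^{1/k}}}{(C_k\log n)^{k(h+1)}}\]
wires. Both $c$ and $h$ may depend on $n$.
\end{theorem}

Thus one constant $c=c(k,\eps)$ gives $n^{k-\eps}$ wires at every depth $h=o(\log n/\log\log n)$. For constant $h$ and $d=\lceil\log^{k+1}n\rceil$, exhaustive search is optimal up to polylogarithmic factors. For $k=2$ the bound is $n^{2-20/\sqrt c-o(1)}$, so constant-depth circuits cannot match the algorithms of~\cite{AWY15,CW16} when $c$ is large.

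Paturi's question has received several partial answers. Choudhury and Sreenivasaiah~\cite{CS24} treated $\OR\circ\AND\circ\OR$ circuits with bounded bottom fan-in. At every constant depth, \cite{CLSS26} obtained $n^{k-\eps}$ wires in dimension $n^{\eps}$, by a reduction from Amano's hyperclique lower bound~\cite{Ama10}. Lin~\cite{Lin26} obtained $n^{\Omega(k)}$ gates in logarithmic dimension, for large constant $k$. The closest work is by Chukhin~\cite{Chu26}. He proved that $n^{k-\eps}$ gates are needed in dimension $(\log n)^{O_{h,k,\eps}(1)}$, and that depth-three circuits for \ov{} need $\Omega(n^2)$ wires in logarithmic dimension. Theorem~\ref{thm:ac0} reaches the conjectured exponent in the conjectured dimension, for all $k$ and all constant depths. It does not subsume the bounds that count gates, or Chukhin's sharper bound at depth three.

\subsection{Lower Bounds for Related Problems}

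Both theorems are preserved by reductions that replace each input bit with a literal or a constant. For example, they hold for the version of $k$-\ov{} in~\cite{KW19}, where all vectors come from a single list. To see this, merge the $k$ lists and add $k$ coordinates, the $a$th of which is $0$ exactly on the vectors of list $a$. The reductions noted in~\cite{KW19} likewise give $n^{2-\eps}$ wire lower bounds for Batch Partial Match, Batch Subset Query and Batch Hamming Nearest Neighbors, at every constant depth and in logarithmic dimension.

Next, $k$-\ov{} has a DNF with $n^kk^d$ terms: choose a tuple, and for each coordinate choose a member that is zero there. Applying Theorem~\ref{thm:formula} with large $k$ gives the following.

\begin{corollary}
For every $\eps>0$, there is an explicit family of polynomial-size DNFs on $N$ variables whose DeMorgan formula complexity is $\Omega(N^{3-\eps})$.
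\end{corollary}

Filmus, Meir and Tal~\cite{FMT23} proved an $N^{3-o(1)}$ bound for an $\AC^0$ function of depth four. We know of no earlier super-quadratic bound for a polynomial-size DNF.

\subsection{The Average-Case Saving for AC0 is Optimal}

Suppose all input bits of single-list \ov{} are independent, and equal $1$ with probability $p$. Kane and Williams showed that $\AC^0$ formulas of size $n^{2-\eps_p}$ then solve the problem with error $o(1)$. Their proof gives $\eps_p=\Omega(p)$ for small $p$. General algorithms save much more~\cite{AAZ24}, but we show that $\AC^0$ circuits cannot.

\begin{theorem}\label{thm:avg}
Fix $p\in(0,1/10]$ and a depth $h$, and let $d=\lceil 2\ln n/\ln(1/(1-p^2))\rceil$. Suppose a family of depth-$h$ circuits solves single-list \ov{} with error $o(1)$, on $2n$ vectors in dimension $d$ whose bits are independently $1$ with probability $p$. Then for large $n$ the circuits have at least $n^{2-16p}$ wires.
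\end{theorem}

So the best possible saving for $\AC^0$ is $\eps_p=\Theta(p)$ as $p\to0$.

\subsection{Intuition}

Start from a random ``no'' instance, and overwrite one random position in each list so that the new vectors form an orthogonal tuple. There are three ideas.

\begin{compactenum}
\item The output depends on all the planted vectors, while a literal depends on at most one. Hence some gate combines information about different planted vectors. This kind of argument comes from Rossman's lower bound for Clique~\cite{Ros08,LRR17}, and it also underlies~\cite{Ama10,Chu26}. Those proofs stop at a gate that sees only part of the planted object. We look at the gate where the \emph{whole} tuple first comes together.

\item If the planted vectors were independent, a fixed gate would rarely play this role, because small $\AC^0$ circuits and small DeMorgan formulas are sensitive to few positions. The vectors are of course dependent. However, \emph{sparse} vectors can be made orthogonal using very weak correlations. A hypercontractive inequality shows that, at a gate with two inputs, these correlations raise a probability $\delta$ to at most $\delta^{1-\eps}$. This already proves Theorem~\ref{thm:ac0}.

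\item For formulas we store a hard function in the last list, as in~\cite{KW19} and in the spirit of Andreev~\cite{And87}. The planted vectors carry the arguments of this function. We show that its truth table can be recovered from a small amount of data about the gates where two planted vectors meet. The expected number of such gates is the formula size divided by nearly $n^2$, while the truth table has about $n$ bits. Counting the gates at which two sensitive subformulas meet is an idea from H\aa stad's shrinkage proof~\cite{Has98,FMT23}.
\end{compactenum}

\section{Lower Bounds}

Throughout, $\log$ is base $2$, and asymptotic notation may hide factors depending on $k$. A \emph{slot} is a pair $(a,i)$, naming the $i$th position of the $a$th list. Appending zero coordinates to every vector does not change the answer, so a lower bound in one dimension holds in all higher dimensions.

\paragraph{Orthogonal tuples that look independent.} Fix $r\geq2$, $D\geq1$ and $p\in(0,1/10]$. A \emph{$p$-biased} vector has independent bits, each equal to $1$ with probability $p$. We use two distributions on tuples $u=(u_1,\ldots,u_r)$ of vectors in $\{0,1\}^D$. In the \emph{null} distribution the vectors are independent and $p$-biased.

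Let $q=p/(1-p)$, and set $\chi(1)=1$ and $\chi(0)=-q$. On a $p$-biased bit, $\chi$ has mean $0$ and second moment $q$. The \emph{planted} distribution has density
\[\prod_{j=1}^{D}\Bigl(1-\prod_{a=1}^r\chi(u_a[j])\Bigr)\]
with respect to the null distribution. This density is nonnegative, and averaging it over any one vector gives $1$. It vanishes if some coordinate is $1$ in all $r$ vectors. So the planted distribution has two properties:
\begin{compactitem}
\item[(P1)] The tuple is always orthogonal.
\item[(P2)] Any $r-1$ of the vectors are independent and $p$-biased.
\end{compactitem}
We write $\Enull$ and $\Epl$ for the two expectations, and $u_S$ for $(u_a)_{a\in S}$. The next lemma is a hypercontractive inequality in the sense of Ahlswede and G\'acs~\cite{AG76}. We prove it directly.

\begin{lemma}\label{lem:corr}
Let $S$ and $T$ be proper subsets of $[r]$. Let $\omega$ be a random variable that is independent of $u$ and has the same law in the null and planted cases. If $\phi=\phi(\omega,u_S)$ and $\psi=\psi(\omega,u_T)$ take values in $[0,1]$, then
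\[\Epl[\phi\psi]\leq\bigl(\Enull[\phi\psi]\bigr)^{1-5p}.\]
\end{lemma}

\begin{proof}
If $S\cup T\neq[r]$, the two expectations are equal by (P2), and we are done. So assume $S\cup T=[r]$. Then $S\setminus T$ and $T\setminus S$ are nonempty. Condition on $\omega$ and $u_{S\cap T}$, whose joint law is the same in both cases. The $D$ coordinates remain independent. In coordinate $j$, the planted law of the remaining bits has density $1-\tau\xi\eta$ with respect to the null law. Here $\tau$, $\xi$ and $\eta$ are the products of $\chi(u_a[j])$ over $a$ in $S\cap T$, $S\setminus T$ and $T\setminus S$, respectively. All three lie in $[-q,1]$, and $\tau$ is fixed. Under the null law, $\xi$ and $\eta$ are independent, with mean $0$ and second moment at most $q$.

{\bf One coordinate.} Let $\rho=1/(1-5p)$. Let $f\geq0$ be a function of the bits indexed by $S\setminus T$, and $g\geq0$ a function of those indexed by $T\setminus S$. With expectations and norms taken under the null law, we claim that
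\begin{equation}\label{eq:onecoord}
\E[(1-\tau\xi\eta)fg]\leq\|f\|_\rho\|g\|_\rho .
\end{equation}
We may assume $\E f=\E g=1$. Put $s=\E[f\xi]$ and $t=\E[g\eta]$, so that $s,t\in[-q,1]$ and the left side is $1-\tau st$. By symmetry, assume $|s|\geq|t|$.

Let $K=\E[f\ln f] \geq 0$. Jensen's inequality gives $K\geq\lambda s-\ln\E e^{\lambda\xi}$ for every real $\lambda$. For $|\lambda|\leq1$ we have $\E e^{\lambda\xi}\leq1+\lambda^2q$, since $e^y\leq1+y+y^2$ on $[-1,1]$. Choosing $\lambda=s/(2\max\{q,|s|\})$ yields
\[K\geq\frac{s^2}{4\max\{q,|s|\}}.\]
We deduce that $-\tau st\leq4qK$. If $|s|\leq q$, then $|\tau st|\leq s^2\leq4qK$. If $|s|>q$, then $s>0$. In this case $-\tau st$ is positive only if $\tau$ or $t$ is negative, and then $|\tau st|\leq qs\leq4qK$.

By Jensen's inequality again, $\E f^\rho=\E[fe^{(\rho-1)\ln f}]\geq e^{(\rho-1)K}$, so $\|f\|_\rho\geq e^{5pK}$. As $4q\leq5p$ and $\|g\|_\rho\geq1$, we get $1-\tau st\leq e^{4qK}\leq\|f\|_\rho\|g\|_\rho$. This proves~\eqref{eq:onecoord}.

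{\bf All coordinates.} The bound $\Epl[fg]\leq\|f\|_\rho\|g\|_\rho$ extends to functions of all $D$ coordinates by induction. Fix the first coordinate and apply the induction hypothesis to the others. This gives a product of two $\rho$-norms, each a function of its own side of the first coordinate. Now apply~\eqref{eq:onecoord} to these two functions.

A $[0,1]$-valued function satisfies $\|\phi\|_\rho\leq(\E\phi)^{1-5p}$. Under the null law, $\phi$ and $\psi$ are conditionally independent. Therefore
\[\Epl[\phi\psi\mid\omega,u_{S\cap T}]\leq\bigl(\Enull[\phi\psi\mid\omega,u_{S\cap T}]\bigr)^{1-5p}.\]
Averaging, and using the concavity of $y\mapsto y^{1-5p}$, completes the proof.
\end{proof}

\subsection{Lower Bound for DeMorgan Formulas}

We need a sensitivity bound for formulas whose variables range over a large alphabet. It is a weighted form of Khrapchenko's bound~\cite{Khr71}, and its proof follows the spectral argument of Koutsoupias~\cite{Kou93} and of Laplante, Lee and Szegedy~\cite{LLS06}.

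Let $\mu$ be a product distribution of full support on strings $x=(x_1,\ldots,x_m)$ over a finite alphabet. For a Boolean function $g$, let $I_j(g,x)$ be the probability that resampling $x_j$ changes the value $g(x)$. Define
\[\sigma_g(x)=\sum_{j=1}^m\sqrt{I_j(g,x)}.\]

\begin{lemma}\label{lem:khr}
Let $g$ be computed by a binary tree of \AND{} and \OR{} gates with $L$ leaves, where each leaf is an arbitrary Boolean function (possibly constant) of one symbol $x_j$. Then $\E_{x\sim\mu}[\sigma_g(x)^2]\leq L$.
\end{lemma}

\begin{proof}
We may assume $g$ is not constant. A \emph{$j$-line} is a maximal set of strings that agree outside position $j$. For a line $\ell$, write $\ell_b=\ell\cap g^{-1}(b)$. Define a matrix $\Gamma_j$ with rows $g^{-1}(1)$ and columns $g^{-1}(0)$ by
\[\Gamma_j[x,y]=\sqrt{\frac{\mu(x)\mu(y)}{\mu(\ell_1)\mu(\ell_0)}}\]
if $x$ and $y$ lie on a common $j$-line $\ell$, and $\Gamma_j[x,y]=0$ otherwise. This matrix is block diagonal, and each block is an outer product of unit vectors. So its spectral norm is at most $1$. Let $\Gamma=\sum_j\Gamma_j$.

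We show that $\|\Gamma\|^2\leq L$, by proving the following by induction. Suppose a node $v$ with $L_v$ leaves below it is $1$ on a set $P$ of rows and $0$ on a set $Q$ of columns. Then the submatrix $\Gamma[P,Q]$ has squared norm at most $L_v$. If $v$ is a leaf reading $x_j$, then every pair in $P\times Q$ differs in position $j$. Only $\Gamma_j$ contributes, and the norm is at most $1$. If $v$ is an \OR{}, both children are $0$ on $Q$, and we partition $P$ according to a child that is $1$. The squared norm is subadditive over a partition of the rows, so the claim follows. An \AND{} is handled by partitioning the columns.

Let $w$ be the vector $(\sqrt{\mu(y)})_{y\in g^{-1}(0)}$. For a row $x$ on the $j$-line $\ell$,
\[(\Gamma_jw)[x]=\sqrt{\mu(x)\mu(\ell_0)/\mu(\ell_1)}\geq\sqrt{\mu(x)\mu(\ell_0)/\mu(\ell)}=\sqrt{\mu(x)I_j(g,x)}.\]
Hence $\sum_{x\in g^{-1}(1)}\mu(x)\sigma_g(x)^2\leq\|\Gamma w\|^2\leq L\cdot\mu(g^{-1}(0))$. Using the transpose, the sum over $g^{-1}(0)$ is at most $L\cdot\mu(g^{-1}(1))$. Add the two bounds.
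\end{proof}

\begin{reminder}{Theorem~\ref{thm:formula}}
For every $k\geq3$ and $\eps>0$ there is a constant $c$ such that, for all large $n$ and all $d\geq c\log n$, every DeMorgan formula for $k$-\ov{} has size at least $n^{3-\frac{3}{2(k-1)}-\eps}$.
\end{reminder}

\begin{proof}
Set
\[r=k-1,\qquad M=\lfloor n^{1/r}\rfloor,\qquad p=\min\{\eps/20,1/10\},\qquad D=\lceil kp^{-r}\ln n\rceil .\]
We work in dimension $d=D+2r\lceil\log M\rceil=O_{k,\eps}(\log n)$. Suppose $k$-\ov{} has a formula of size $L_0\leq n^3$. By Theorem~\ref{thm:balance} in Appendix~\ref{app:balance}, it has a formula $F$ of size $L\leq L_0\cdot n^{o(1)}$ and depth $H=n^{o(1)}$.

For a node $g$ of $F$, let $L_g$ be the number of leaves in its subtree. For a gate $g$, let $g'$ and $g''$ be its left and right children. Every leaf has at most $H$ gates above it, so for every node $v$,
\begin{equation}\label{eq:sumL}
\sum_{\text{gates $g$ in the subtree of $v$}}L_g\leq HL_v .
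\end{equation}

{\bf Step 1: Storing a function in the last list.} For $t\in[M]$, let $\enc(t)$ be the $\lceil\log M\rceil$-bit binary expansion of $t-1$, followed by its complement. Then $\enc(t)$ is nonzero, and it is orthogonal to the complement $\overline{\enc(t')}$ exactly when $t=t'$.

Split the $d$ coordinates into an initial part of length $D$ and $r$ blocks of length $2\lceil\log M\rceil$. Each slot of a list $a\in[r]$ will hold a \emph{key} in $\{0,1\}^D$ and a \emph{label} $t\in[M]$. Its vector has the key in the initial part, $\enc(t)$ in block $a$, and ones in the other blocks.

Let $f:[M]^r\to\{0,1\}$ be any function. For each $z\in f^{-1}(1)$, put the vector
\[\bigl(1^D,\overline{\enc(z_1)},\ldots,\overline{\enc(z_r)}\bigr)\]
in list $k$. There are at most $M^r\leq n$ of these, and we fill the remaining positions with all-ones vectors. With list $k$ fixed in this way, $F$ accepts if and only if there are $r$ slots, one from each other list, whose keys are orthogonal and whose labels form a point of $f^{-1}(1)$. From now on we view each node of $F$ as a function of the contents of the $rn$ remaining slots. Each leaf is a function of at most one slot.

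{\bf Step 2: Planting the arguments of $f$.} Let $x$ assign independent contents to these slots, each consisting of a $p$-biased key and an independent uniform label. Independently choose uniform indices $i_1,\ldots,i_r\in[n]$ and a planted tuple $u=(u_1,\ldots,u_r)$ of keys.

For $z\in([M]\cup\{*\})^r$, modify $x$ by writing the key $u_a$ and the label $z_a$ into slot $(a,i_a)$, for every $a$ with $z_a\neq*$. Let $g[z]$ be the value of a node $g$ on the resulting input. We write $g[*]$ when all entries of $z$ are $*$, and $g[a{:}t]$ when $z_a=t$ and all other entries are $*$.

Call the outcome $(x,i,u)$ \emph{good} if, after all $r$ planted keys are written, $(i_1,\ldots,i_r)$ is the only tuple with orthogonal keys. By (P2), any other tuple has independent $p$-biased keys. So the outcome is good with probability at least $1-n^r(1-p^r)^D\geq1-1/n$. By (P1), a good outcome satisfies
\begin{equation}\label{eq:computesf}
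F[z]=f(z)\qquad\text{for all }z\in[M]^r .
\end{equation}

For a node $g$ and $a\in[r]$, define
\[A_a(g)=\{t\in[M]:g[a{:}t]\neq g[*]\}.\]
For fixed $f$, this set depends only on $x$, $i_a$ and $u_a$. A \emph{junction} is a triple $(g,a,b)$, with $g$ a gate and $a\neq b$, such that $A_a(g')$ and $A_b(g'')$ are both nonempty. It \emph{covers} a point $z\in[M]^r$ if $z_a\in A_a(g')$ and $z_b\in A_b(g'')$. We claim:

\begin{quote}
$(\dagger)$ Let $z\in[M]^r$, and let $v$ be a node whose subtree contains no junction covering $z$. Then $v[z]\neq v[*]$ if and only if $z_a\in A_a(v)$ for some $a\in[r]$.
\end{quote}

To prove $(\dagger)$, regard every node as a function on the cube $\prod_a\{*,z_a\}$. A leaf depends on at most one coordinate of this cube. If $v$ depended on two or more, its subtree would contain a gate $g$ that depends on two or more while each of its children depends on at most one. Then $g'$ is a nonconstant function of a single coordinate $a$, and $g''$ is a nonconstant function of a single coordinate $b\neq a$. So $(g,a,b)$ is a junction covering $z$, a contradiction. Thus $v$ depends on at most one coordinate, and $(\dagger)$ follows.

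{\bf Step 3: A description of $f$.} For a non-root node $v$, let $\bar v$ be its sibling. Let $J_{ab}(v)\in\{0,1\}$ indicate whether the subtree of $v$ contains a junction of the form $(g,a,b)$. Given $f$ and a good outcome, record the following data.

\begin{compactenum}
\item The bit $F[*]$ and the sets $A_1(F),\ldots,A_r(F)$.
\item Every junction $(g,a,b)$, with its sets $A_a(g')$ and $A_b(g'')$. Along with it, for each of the at most $2H$ nodes $v$ that are children of $g$ or of an ancestor of $g$, record the bit $v[*]$ and the sets $A_a(v)\cap A_a(g')$ and $A_b(v)\cap A_b(g'')$.
\item The triple $(v,e,A_e(v))$, whenever $A_e(v)$ is nonempty and $J_{ab}(\bar v)=1$ for some $a,b$ different from $e$.
\end{compactenum}

A node or a label can be named with $O(\log n)$ bits. The intersections in item 2 can be written as bit strings of lengths $|A_a(g')|$ and $|A_b(g'')|$. So the data fit in a binary string of length
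\begin{equation}\label{eq:length}
O(M)+O(H+\log n)\cdot(X+Y),
\end{equation}
where
\[X=\sum_{\text{junctions }(g,a,b)}\bigl(|A_a(g')|+|A_b(g'')|\bigr),\qquad
Y=\sum_{v\neq\text{root}}\ \sum_{a,b,e\text{ distinct}}|A_e(v)|\cdot J_{ab}(\bar v).\]
(When $k=3$, item 3 is empty and $Y=0$.)

A decoder who knows $F$, but neither $f$ nor the outcome, can recover $f(z)$ from this string for every $z\in[M]^r$. From item 2 it finds the junctions that cover $z$. Let $U$ be the set consisting of their gates and all ancestors of those gates. Claim $(\dagger)$ applies to every node outside $U$. If $U$ is empty, then $(\dagger)$ and item 1 give $F[z]$.

Otherwise, consider a node $v\notin U$ whose parent is in $U$. Some junction $(g,a,b)$ covering $z$ lies in the subtree of that parent, and it does not lie in the subtree of $v$. The bit $v[*]$ is recorded with this junction. There are two cases.
\begin{compactitem}
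\item The gate $g$ is the parent of $v$. Then $z_a\in A_a(v)$ or $z_b\in A_b(v)$, so $v[z]\neq v[*]$ by $(\dagger)$.
\item The gate $g$ is in the subtree of $\bar v$. Since $z_a\in A_a(g')$ and $z_b\in A_b(g'')$, item 2 tells whether $z_a\in A_a(v)$ and whether $z_b\in A_b(v)$. Since $J_{ab}(\bar v)=1$, item 3 gives $A_e(v)$ for every $e\notin\{a,b\}$; if it is not listed, it is empty. So $(\dagger)$ gives $v[z]$.
\end{compactitem}
Knowing all these values, the decoder evaluates the gates of $U$ from the bottom up. It obtains $F[z]$, which equals $f(z)$ by~\eqref{eq:computesf}.

There are $2^{M^r}$ functions $f$, and fewer than $2^{M^r}$ strings of length less than $M^r$. So some $f$ is not decoded from any such string. Fix this $f$. Then~\eqref{eq:length} is at least $M^r$ on every good outcome. As $M^r=\Theta(n)$ and $M\leq\sqrt n$, we conclude that
\begin{equation}\label{eq:XYlower}
\Epl[X+Y]\geq n^{1-o(1)}.
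\end{equation}

{\bf Step 4: The description is short on average.} Let $\alpha_a(g)=|A_a(g)|/M$. The average of $\alpha_a(g)$ over a $p$-biased key $u_a$ is exactly $I_{(a,i_a)}(g,x)$. By concavity of the square root,
\begin{equation}\label{eq:alpha}
\E\bigl[\alpha_a(g)\bigm|x\bigr]\leq\E\bigl[\sqrt{\alpha_a(g)}\bigm|x\bigr]\leq\frac1n\sum_{i=1}^n\sqrt{I_{(a,i)}(g,x)}\leq\frac{\sigma_g(x)}{n}.
\end{equation}

We first estimate everything with $u$ drawn from the null distribution. Then the pairs $(i_a,u_a)$ are independent given $x$. For a gate $g$ and $a\neq b$, inequality~\eqref{eq:alpha}, Cauchy--Schwarz and Lemma~\ref{lem:khr} give
\begin{equation}\label{eq:pair}
\Enull\sqrt{\alpha_a(g')\alpha_b(g'')}\leq\frac{\E[\sigma_{g'}\sigma_{g''}]}{n^2}\leq\frac{\sqrt{L_{g'}L_{g''}}}{n^2}\leq\frac{L_g}{n^2}.
\end{equation}
If $(g,a,b)$ is a junction, then $M\sqrt{\alpha_a(g')\alpha_b(g'')}\geq1$. So~\eqref{eq:pair} and~\eqref{eq:sumL} imply
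\[\Enull[J_{ab}(\bar v)]\leq MHL_{\bar v}/n^2 .\]
Let $\beta(x)=\Enull[J_{ab}(\bar v)\mid x]$. It lies in $[0,1]$, so $\E[\beta^2]\leq\E[\beta]$. If $v$ has parent $g$ and $a,b,e$ are distinct, we obtain
\begin{equation}\label{eq:triple}
\Enull[\alpha_e(v)J_{ab}(\bar v)]\leq\frac{\E[\sigma_v\beta]}{n}\leq\frac{\sqrt{L_v}}{n}\cdot\frac{\sqrt{MHL_{\bar v}}}{n}\leq\frac{\sqrt{MH}\,L_g}{n^2}.
\end{equation}

Now apply Lemma~\ref{lem:corr} with $\omega=(x,i)$. For~\eqref{eq:pair} the two subsets are $\{a\}$ and $\{b\}$. For~\eqref{eq:triple} they are $\{e\}$ and $\{a,b\}$, which are proper because $a,b,e$ are distinct. The final bound $B$ in either inequality is at least $n^{-2}$, so $B^{1-5p}\leq n^{10p}B$. Hence both final bounds hold under the planted distribution, after multiplying them by $n^{10p}$.

The two sets of a junction have sizes between $1$ and $M$. Therefore
\[|A_a(g')|+|A_b(g'')|\leq2\sqrt M\sqrt{|A_a(g')|\,|A_b(g'')|}=2M^{3/2}\sqrt{\alpha_a(g')\alpha_b(g'')}.\]
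Summing over gates with~\eqref{eq:sumL}, we get
\[\Epl[X]\leq2r^2M^{3/2}HL\,n^{10p-2},\qquad\Epl[Y]\leq2r^3M^{3/2}H^{3/2}L\,n^{10p-2}.\]
Comparing with~\eqref{eq:XYlower} gives $L\geq n^{3-10p-o(1)}/M^{3/2}$. Since $10p\leq\eps/2$, $M\leq n^{1/(k-1)}$ and $L\leq L_0\cdot n^{o(1)}$, the theorem follows.
\end{proof}

\subsection{Lower Bound for Constant-Depth Circuits}\label{sec:ac0}

Here we plant in all $k$ lists, so $r=k$ and $D=d$. Let $x$ be an instance whose $kn$ vectors are independent and $p$-biased. Independently choose uniform indices $i_1,\ldots,i_k\in[n]$ and a tuple $u$, either null or planted. For $R\subseteq[k]$, let $x^R$ be $x$ with $u_a$ written into slot $(a,i_a)$ for each $a\in R$.

For a function $g$ on instances, let $\Dep(g)$ be the set of $a\in[k]$ such that $g(x^R)\neq g(x^{R\cup\{a\}})$ for some $R$. We first show that in the null case, two small circuits rarely notice all $k$ new vectors between them. Bounds of this kind are the basis of Rossman's method~\cite{Ros08}.

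\begin{lemma}\label{lem:null}
There is a constant $C$, depending only on $k$, with the following property. If $g_1$ and $g_2$ have depth-$h$ circuits with at most $n^k$ wires each, then for $u$ drawn from the null distribution,
\[\Pr\bigl[\Dep(g_1)\cup\Dep(g_2)=[k]\bigr]\leq(C\log n)^{k(h+1)}/n^k.\]
\end{lemma}

\begin{proof}
Take two independent $p$-biased instances. For $y\in\{0,1\}^{[k]\times[n]}$, let $x(y)$ copy each slot from the first or the second instance, according to the corresponding bit of $y$. Let $y$ be uniform, and let $\bar y$ be its complement. Then $x(y)$ and $x(\bar y)$ are independent $p$-biased instances. So we may take $x=x(y)$, and let $u_a$ be the vector in slot $(a,i_a)$ of $x(\bar y)$. With this choice $x^R=x(y^R)$, where $y^R$ is $y$ with the bits $(a,i_a)$ flipped for $a\in R$.

Fix the two instances. Each bit of $x(y)$ is now a constant or a literal of $y$. So $g_1(x(y))$ and $g_2(x(y))$ have depth-$h$ circuits in $y$ with at most $n^k$ gates each. Let $\mathcal D$ be the event in the statement, which now depends only on $y$ and $i$.

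Put $t=\lceil2k\log n\rceil$ and $\pi=(10t)^{-h}$. Independently of $y$ and $i$, place each of the $kn$ variables in a set $V$ with probability $\pi$. Fixing the variables outside $V$ to their values in $y$ is a $\pi$-random restriction. By Corollary~\ref{cor:switch} in Appendix~\ref{app:switch}, except with probability $2n^k2^{-t}\leq2n^{-k}$, a single decision tree of depth at most $2t$ outputs the values of both restricted functions. We choose this tree as a function of $y$ and $V$ only.

Let $\mathcal F$ be the event that all $k$ variables $(a,i_a)$ lie in $V$. Then $\Pr[\mathcal D\cap\mathcal F]=\pi^k\Pr[\mathcal D]$. Suppose that $\mathcal D$ and $\mathcal F$ hold and that the tree exists. We claim that $[k]$ has an ordering $a_1,\ldots,a_k$ such that, for each $j$, the tree queries the variable $(a_j,i_{a_j})$ on some input $y^R$ with $R\subseteq\{a_1,\ldots,a_{j-1}\}$.

Build the ordering greedily, and suppose it gets stuck at a proper subset $A$ of $[k]$. Then for every $R\subseteq[k]$, the tree follows the same path on $y^R$ as on $y^{R\cap A}$. By $\mathcal F$, all these inputs are consistent with the restriction. Hence $\Dep(g_1)\cup\Dep(g_2)\subseteq A$, contradicting $\mathcal D$.

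Now fix $y$, $V$ and an ordering. Given $i_{a_1},\ldots,i_{a_{j-1}}$, the tree queries at most $2^{j-1}\cdot2t\leq2^kt$ variables on the inputs in question, and $i_{a_j}$ is still uniform. A union bound over the orderings gives
\[\pi^k\Pr[\mathcal D]\leq k!\,(2^kt/n)^k+2n^{-k},\]
and the lemma follows.
\end{proof}

\begin{reminder}{Theorem~\ref{thm:ac0}}
For every $k\geq2$ there is a constant $C_k$ such that the following holds for all large $n$. If $d=c\log n$ with $c\geq20^k$, then every depth-$h$ circuit for $k$-\ov{} has at least $n^{k-10k/c^{1/k}}/(C_k\log n)^{k(h+1)}$ wires.
\end{reminder}

\begin{proof}
Consider a depth-$h$ circuit for $k$-\ov{} with $W$ wires. We may assume $W\leq n^k$. Replace each gate by a chain of fan-in-two gates that absorbs its inputs one at a time. The new circuit has at most $W$ gates. Each of them computes the \AND{} or \OR{} of some of the inputs to an original gate, so Lemma~\ref{lem:null} applies to any two nodes of the new circuit.

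Set $p=2/c^{1/k}\leq1/10$, and let $u$ be planted. By (P1), $x^{[k]}$ is a ``yes'' instance. By (P2), for $R\neq[k]$ the instance $x^R$ has the same law as $x$. So it is a ``yes'' instance with probability at most
\[n^k(1-p^k)^d\leq n^ke^{-2^k\log n}\leq1/n .\]
Thus with probability at least $1-2^k/n\geq1/2$, the circuit accepts $x^R$ only for $R=[k]$. In that case the output has $\Dep=[k]$.

A literal has $|\Dep|\leq1$. So in that case there is a first gate, in topological order, with $\Dep=[k]$. Its two inputs $g_1,g_2$ satisfy
\begin{equation}\label{eq:merge}
\Dep(g_1)=S,\qquad\Dep(g_2)=T
\end{equation}
for some proper subsets $S,T$ of $[k]$ with $S\cup T=[k]$.

Fix a gate and such a pair $S,T$. Let $\phi$ indicate the event that the map $R\mapsto g_1(x^R)$, \emph{restricted to $R\subseteq S$}, depends on every element of $S$. Define $\psi$ in the same way from $g_2$ and $T$. Then $\phi$ is a function of $(x,i,u_S)$, and $\psi$ is a function of $(x,i,u_T)$. Moreover, \eqref{eq:merge} implies $\phi\psi=1$, which in turn implies $\Dep(g_1)\cup\Dep(g_2)=[k]$. By Lemmas~\ref{lem:corr} and~\ref{lem:null}, the probability of~\eqref{eq:merge} is at most
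\[\Epl[\phi\psi]\leq\bigl(\Enull[\phi\psi]\bigr)^{1-5p}\leq(C\log n)^{k(h+1)}\,n^{-k(1-5p)}.\]
There are at most $W$ gates and at most $4^k$ pairs $S,T$. Therefore
\[1/2\leq4^kW\,(C\log n)^{k(h+1)}\,n^{-k(1-5p)}.\]
Since $5pk=10k/c^{1/k}$, this is the claimed bound.
\end{proof}

\section{A Matching Lower Bound in the Average Case}

When two $p$-biased vectors are conditioned to be orthogonal, they become slightly sparser. This is the effect exploited by the formulas of~\cite{KW19}. We show that it is worth only a factor of $n^{O(p)}$.

\begin{reminder}{Theorem~\ref{thm:avg}}
Fix $p\in(0,1/10]$ and $h$, and let $d=\lceil 2\ln n/\ln(1/(1-p^2))\rceil$. Depth-$h$ circuits that solve single-list \ov{} with error $o(1)$, on $2n$ independent $p$-biased vectors in dimension $d$, have at least $n^{2-16p}$ wires for large $n$.
\end{reminder}

\begin{proof}
Suppose the circuit has $W\leq n^2$ wires. Regard the two halves of the input as two lists, and use the notation of Section~\ref{sec:ac0} with $k=2$. The instance $x$ is $p$-biased, but we now draw $u$ from the planted distribution with bias $p'=p/(1+p)$. Each coordinate of $(u_1,u_2)$ is then $(1,0)$ or $(0,1)$ with probability $p'$ each, and $(0,0)$ otherwise. This is exactly the law of two $p$-biased vectors conditioned on being orthogonal.

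Our choice of $d$ gives
\[\lambda:=n^2(1-p^2)^d\in[1/2,1],\qquad 2(1-p^2)\ln n\leq p^2d\leq2\ln n+p^2 .\]
Let $w$ be the density of a $p'$-biased vector with respect to a $p$-biased one. Under the $p$-biased law,
\begin{equation}\label{eq:w}
\E[w^2]=\Bigl(1+\frac{(p-p')^2}{p(1-p)}\Bigr)^d\leq(1+p^3)^d\leq2n^{2p}.
\end{equation}

{\bf The circuit is almost always correct on all four instances $x^R$.} By Cauchy--Schwarz, it suffices to show that the density of each $x^R$ with respect to $x$ has bounded second moment. The density of $x^{\{a\}}$ is the average of $w$ over the $n$ vectors of list $a$. Its second moment is at most $1+2n^{2p-1}$, by~\eqref{eq:w}. The density of $x^{\{1,2\}}$ is $Z/\lambda$, where $Z$ counts the orthogonal pairs with one vector in each half. Splitting into equal, disjoint and overlapping pairs gives
\[\E[Z^2]\leq\lambda+\lambda^2+2n^3(1-2p^2+p^3)^d\leq2+2n^{2p-1},\]
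where we used $1-2p^2+p^3\leq(1-p^2)^{2-p}$.

{\bf The output often depends on both planted vectors.} For each pair of input vectors, being non-orthogonal is an increasing event. Increasing events are positively correlated under a product distribution~\cite{Har60}. So $x$ is a ``no'' instance with probability at least $(1-n^{-2})^{2n^2}\geq e^{-3}$. The vector $u_a$ is orthogonal to some vector of $x$ with probability at most $2n\,e^{-pp'd}\leq2n^{2p-1}$. By Markov's inequality and~\eqref{eq:w}, we also have $\Pr[w(u_a)>n^{3p}]\leq2n^{-p}$.

Hence with probability at least $e^{-3}-o(1)$, the circuit accepts $x^{\{1,2\}}$, rejects the other three instances, and both $w(u_1)$ and $w(u_2)$ are at most $n^{3p}$.

{\bf Counting gates.} Convert to fan-in two as before. On the event just described, some gate has inputs $g_1,g_2$ (in one of the two orders) with $\Dep(g_1)=\{1\}$ and $\Dep(g_2)=\{2\}$. Fix a gate and an order. For $a=1,2$, let $\phi_a$ indicate that $g_a(x^{\{a\}})\neq g_a(x)$ and $w(u_a)\leq n^{3p}$.

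If $u_1,u_2$ were independent and $p$-biased, Lemma~\ref{lem:null} would give $\E[\phi_1\phi_2]\leq n^{-2+o(1)}$. If they were independent and $p'$-biased, the expectation would be at most $n^{6p}$ times larger, by the bound on $w$. Now Lemma~\ref{lem:corr}, applied with bias $p'\leq p$, gives
\[\Epl[\phi_1\phi_2]\leq n^{-(2-6p)(1-5p)+o(1)}.\]
A union bound over the gates yields $W\geq n^{2-16p+30p^2-o(1)}$, which exceeds $n^{2-16p}$ for large $n$.
\end{proof}

\section{Conclusion}

The main problem we leave open is whether 3-\ov{} needs DeMorgan formulas of size $n^{3-\eps}$. Our proof loses the factor $M^{3/2}$, which is $n^{3/4}$ when $k=3$. A factor $M$ is the cost of writing down a set of labels, and a further $\sqrt M$ is lost on junctions whose two sets have very different sizes. For branching programs, and for formulas with parity gates, Lemma~\ref{lem:khr} fails, and the quadratic barrier discussed in~\cite{KW19} remains.

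For $\AC^0$, the natural next question is whether $k$-\ov{} needs $n^{k-\eps}$ \emph{gates} in logarithmic dimension. Theorem~\ref{thm:ac0} implies only $n^{k/2-\eps}$ gates. Our union bound treats each pair of signals that meet as a separate event, and one gate of large fan-in can bring many pairs together.

\begin{thebibliography}{CLSS26}
\small

\bibitem[AAZ24]{AAZ24} J. Alman, A. Andoni, and H. Zhang. Faster algorithms for average-case orthogonal vectors and closest pair problems. arXiv:2410.22477, 2024.

\bibitem[AG76]{AG76} R. Ahlswede and P. G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Annals of Probability}, 4(6), 1976.

\bibitem[Ama10]{Ama10} K. Amano. $k$-Subgraph isomorphism on $\AC^0$ circuits. \emph{Computational Complexity}, 19(2), 2010.

\bibitem[And87]{And87} A. E. Andreev. On a method for obtaining more than quadratic effective lower bounds for the complexity of $\pi$-schemes. \emph{Moscow University Mathematics Bulletin}, 42(1), 1987.

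\bibitem[AWY15]{AWY15} A. Abboud, R. Williams, and H. Yu. More applications of the polynomial method to algorithm design. In \emph{SODA}, 2015.

\bibitem[BB94]{BB94} M. L. Bonet and S. R. Buss. Size-depth tradeoffs for Boolean formulae. \emph{Information Processing Letters}, 49(3), 1994.

\bibitem[BI15]{BI15} A. Backurs and P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). In \emph{STOC}, 2015.

\bibitem[Chu26]{Chu26} N. Chukhin. Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231, 2026.

\bibitem[CLSS26]{CLSS26} T. Choudhury, N. Limaye, K. Sreenivasaiah, and S. Srinivasan. New and improved concrete lower bounds for orthogonal vectors. arXiv:2607.23799, 2026.

\bibitem[CS24]{CS24} T. Choudhury and K. Sreenivasaiah. Depth-3 circuit lower bounds for $k$-OV. In \emph{STACS}, 2024.

\bibitem[CW16]{CW16} T. M. Chan and R. Williams. Deterministic APSP, orthogonal vectors, and more: Quickly derandomizing Razborov--Smolensky. In \emph{SODA}, 2016.

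\bibitem[FMT23]{FMT23} Y. Filmus, O. Meir, and A. Tal. Shrinkage under random projections, and cubic formula lower bounds for $\AC^0$. \emph{Theory of Computing}, 19(7), 2023.

\bibitem[Har60]{Har60} T. E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proceedings of the Cambridge Philosophical Society}, 56, 1960.

\bibitem[H\aa s86]{Has86} J. H\aa stad. Almost optimal lower bounds for small depth circuits. In \emph{STOC}, 1986.

\bibitem[H\aa s98]{Has98} J. H\aa stad. The shrinkage exponent of De Morgan formulas is 2. \emph{SIAM Journal on Computing}, 27(1), 1998.

\bibitem[Khr71]{Khr71} V. M. Khrapchenko. A method of determining lower bounds for the complexity of $\Pi$-schemes. \emph{Matematicheskie Zametki}, 10(1), 1971.

\bibitem[Kou93]{Kou93} E. Koutsoupias. Improvements on Khrapchenko's theorem. \emph{Theoretical Computer Science}, 116(2), 1993.

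\bibitem[KW19]{KW19} D. Kane and R. Williams. The orthogonal vectors conjecture for branching programs and formulas. In \emph{ITCS}, 2019. arXiv:1709.05294.

\bibitem[Lin26]{Lin26} H. Lin. Fine-grained $\AC^0$ lower bounds for $k$-OV, $k$-XOR, and $k$-SUM via colored subgraph isomorphism. arXiv:2608.08578, 2026.

\bibitem[LLS06]{LLS06} S. Laplante, T. Lee, and M. Szegedy. The quantum adversary method and classical formula size lower bounds. \emph{Computational Complexity}, 15(2), 2006.

\bibitem[LRR17]{LRR17} Y. Li, A. Razborov, and B. Rossman. On the $\AC^0$ complexity of subgraph isomorphism. \emph{SIAM Journal on Computing}, 46(3), 2017.

\bibitem[Nec66]{Nec66} E. I. Nechiporuk. On a Boolean function. \emph{Doklady Akademii Nauk SSSR}, 169(4), 1966.

\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Ros08]{Ros08} B. Rossman. On the constant-depth complexity of $k$-clique. In \emph{STOC}, 2008.

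\bibitem[Tal14]{Tal14} A. Tal. Shrinkage of De Morgan formulae by spectral techniques. In \emph{FOCS}, 2014.

\bibitem[VW18]{VW18} V. Vassilevska Williams. On some fine-grained questions in algorithms and complexity. In \emph{Proceedings of the ICM}, 2018.

\bibitem[Wil05]{Wil05} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoretical Computer Science}, 348(2--3), 2005.

\end{thebibliography}

\appendix

\section{Balancing Formulas}\label{app:balance}

We use the theorem of Bonet and Buss, in the form stated in~\cite{FMT23}.

\begin{theorem}[\cite{BB94}]\label{thm:balance}
For every $\gamma>0$, a DeMorgan formula of size $s$ has an equivalent DeMorgan formula of size at most $s^{1+\gamma}$ and depth $O(2^{1/\gamma}\log s)$. The implied constant does not depend on $\gamma$.
\end{theorem}

For $s\leq n^3$, taking $\gamma=1/\sqrt{\log n}$ gives size $s\cdot n^{o(1)}$ and depth $n^{o(1)}$.

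\section{The Switching Lemma}\label{app:switch}

A \emph{$\pi$-random restriction} independently leaves each variable free with probability $\pi$, and otherwise sets it to a uniform bit.

\begin{theorem}[\cite{Has86}; see {\cite[Section 4.4]{OD14}}]\label{thm:switch}
Let $\pi\leq1/5$. Under a $\pi$-random restriction, a DNF or CNF of width at most $m$ has decision tree depth at least $t$ with probability at most $(5\pi m)^t$.
\end{theorem}

\begin{corollary}\label{cor:switch}
Let $t\geq1$ be an integer. Under a $(10t)^{-h}$-random restriction, a depth-$h$ circuit with $s$ gates has decision tree depth more than $t$ with probability at most $s2^{-t}$.
\end{corollary}

\begin{proof}
Apply $h$ successive $1/(10t)$-random restrictions. Suppose that before round $j$, every node of height less than $j$ has a decision tree of depth at most $t$. This holds for $j=1$, since literals have height $0$. Each gate of height $j$ is then a DNF or CNF of width at most $t$. By Theorem~\ref{thm:switch}, after round $j$ it has a decision tree of depth at most $t$, except with probability $2^{-t}$. Each gate is considered in one round only, so a union bound finishes the proof.
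\end{proof}

\end{document}
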